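\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,paralist}

\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\length}{\mathrm{length}\,}
\newcommand{\et}{\mathrm{et}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fc}{{\mathfrak c}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\fv}{{\mathfrak v}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\fP}{{\mathfrak P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}

\newtheorem{itheorem}{Theorem}
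\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}

\title{\bf Neukirch's theorem for\\ unramified fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an anabelian theorem for the schemes $\Spec(\O_k)$, with no prime removed. There is a totally real number field $k_0$ such that, among the totally real fields $k\supset k_0$, the Galois group of the maximal unramified extension of $k$, together with its complex conjugations, determines the Dedekind zeta function of $k$ and of every totally real unramified extension of~$k$. In particular, it determines $k$ if $k$ is Galois over~$\Q$. The same holds for the \'etale homotopy type of $\Spec(\O_k)$.
\end{abstract}

\section{Introduction}

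For a number field $k\subset\C$ let $k^\nr$ be the maximal extension of $k$ which is unramified at all nonarchimedean primes, so that
\[
G=\Gal(k^\nr|k)=\pi_1^\et(X),\qquad X=\Spec(\O_k).
\]
If $k'$ is a second number field, with group $G'$, we call an isomorphism of profinite groups $\sigma\colon G\to G'$ \lq real\rq\ if it maps the set of complex conjugations in $G$ onto the set of complex conjugations in $G'$. For a subextension $E$ of $k^\nr|k$ we always write $E'$ for the subextension of $k'^{\,\nr}|k'$ which corresponds to $E$ under~$\sigma$.

\smallskip
Schmidt \cite{S1}, \cite{S2} proved that, for an odd prime number $p$, one can make $X$ a $K(\pi,1)$ for $p$ by removing a finite set $S$ of primes not dividing $p$. A Galois group with finite and tame ramification then controls the $p$-adic \'etale homotopy type of $X\sm S$. In Grothendieck's anabelian philosophy, asphericity is the first step, and the next question is whether such a group, or the homotopy type, remembers the curve (cf.\ \cite{SS}). For affine hyperbolic curves over finite fields this is a theorem of Tamagawa \cite{Ta}. For number fields, the following is known.

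\smallskip
\begin{compactitem}
\item The absolute Galois group of $k$ determines $\zeta_k$, and hence $k$ if $k|\Q$ is Galois (Neukirch \cite{Ne}). In fact every isomorphism of absolute Galois groups comes from a field isomorphism (Uchida, see \cite{NSW}, XII,\,\S2).
\item The maximal three-step solvable quotient determines $k$ (Sa\"{\i}di--Tamagawa \cite{ST}), and so does the maximal tamely ramified quotient (Karshon--Shusterman \cite{KS}).
\item There are versions for $\pi_1^\et(X\sm S)$ if $S$ is large in the sense of density (Ivanov \cite{I1}, Shimizu \cite{Sh}).
\item For finite $S$, Ivanov \cite{I2} gave a conditional reconstruction of decomposition groups and norms. It takes a part of the cyclotomic character and the regulators of all coverings as additional data.
\end{compactitem}

\smallskip\noindent
All these results use local Galois groups at ramified primes or a cyclotomic character. The group $G$ offers neither. Its decomposition groups are procyclic, and each of its open subgroups has finite abelianization.

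\bigskip
In this paper we treat the case $S=\varnothing$. We show that Neukirch's theorem holds for the group $G$ as soon as the totally real field $k$ is large enough.

\begin{itheorem}\label{main}
There exists a totally real number field $k_0$ with the following property. Let $k$ and $k'$ be totally real number fields containing $k_0$ and let
\[
\sigma\colon \pi_1^\et(\Spec(\O_k))\longrightarrow \pi_1^\et(\Spec(\O_{k'}))
\]
be a real isomorphism. Then $\zeta_E(s)=\zeta_{E'}(s)$ for every finite totally real extension $E$ of $k$ in $k^\nr$. In particular, $\zeta_k(s)=\zeta_{k'}(s)$, and $k=k'$ if $k$ is Galois over~$\Q$.
\end{itheorem}

\noindent
{\bf Remarks:} 1. No relation between the degrees or the discriminants of $k$ and $k'$ is assumed. Every totally real number field lies in a totally real Galois field containing $k_0$.

\smallskip\noindent
2. Some hypothesis is necessary: $G$ is trivial both for $\Q(\sqrt2)$ and for $\Q(\sqrt5)$. We use the inclusion $k_0\subset k$ only through a local condition, namely that the ramification indices of $k$ above a fixed finite set of prime numbers are divisible by a fixed integer.

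\smallskip\noindent
3. The proof applies without change to the maximal prosolvable quotient of $G$, i.e.\ to the Galois group of the narrow Hilbert class field tower.

\smallskip\noindent
4. We do not obtain the analogue of Uchida's refinement, that $\sigma$ is induced by a field isomorphism, and the method does not apply to fields with a complex place.

\bigskip
Let $k^+$ be the maximal totally real subextension of $k^\nr|k$ and put $G^+=\Gal(k^+|k)$. A real isomorphism induces an isomorphism $G^+\to G'^+$. The primes of $k$ can be located in this quotient.

\begin{itheorem}\label{local}
Under the assumptions of Theorem~\ref{main}, there is a bijection $\p\mapsto\p'$ between the nonarchimedean primes of $k$ and those of $k'$ such that $N(\p)=N(\p')$ and $\sigma$ maps the decomposition groups of $\p$ in $G^+$ onto the decomposition groups of $\p'$ in $G'^+$.
\end{itheorem}

The \'etale homotopy type sees the archimedean places, so in the next statement no assumption on complex conjugations is needed.

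\begin{itheorem}\label{homotopy}
Let $k$ and $k'$ be number fields containing $k_0$, and let $k$ be totally real. If $\Spec(\O_k)_\et$ and $\Spec(\O_{k'})_\et$ are weakly equivalent, then $\zeta_k(s)=\zeta_{k'}(s)$. If moreover $k$ is Galois over $\Q$, then $k=k'$.
\end{itheorem}

The main difficulty is related to a question raised in \cite{S1}, after Theorem~3: can a prime split completely in the maximal tame $p$-extension considered there? More generally, different primes might have the same Frobenius class in a tamely and finitely ramified tower. For the number of completely split primes up to $y$, Ihara's inequality \cite{Ih} gives a bound of about $y^{1/2}$ under the generalized Riemann hypothesis. We construct a tower in which all such coincidences are rare, unconditionally.

\begin{itheorem}\label{separate}
There is a totally real, prosolvable, tamely ramified Galois extension $\Omega|\Q$, unramified outside a finite set, with the following property. For all but $O(y^{1/20})$ prime numbers $\ell\leq y$, the Frobenius class of $\ell$ in $\Gal(\Omega|\Q)$ is nontrivial and differs from that of every other unramified prime number $\ell'\leq y$.
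\end{itheorem}

The proof of Theorem~\ref{main} runs as follows. The group $G$ knows the class groups of the CM fields in $k^\nr$, with their Galois action. By the work of Dasgupta, Kakde, Silliman and Wang on the Brumer--Stark conjecture, it therefore knows many $L$-values up to units. The Fourier transform of the logarithms of these values is a sum of terms $\pm1/N(\fP)$, placed at the classes of the primes~$\fP$. We show that the unknown units affect very few Fourier coefficients, and that the tower of Theorem~\ref{separate} keeps the terms apart. The norms can then be read off.

The idea of using the class number formula in place of Tamagawa's Lefschetz trace formula is due to Ivanov \cite{I2}. For the reconstruction of a field from full $L$-series, rather than from single values, see \cite{CSLMS}.

\bigskip
After two preliminary observations, we construct $k_0$ in section~\ref{choice} and prove Theorem~\ref{separate} in section~\ref{sepsect}. Section~\ref{review} states the results on Stickelberger elements that we need. At the prime $2$ they rest on the preprints \cite{DKSW} and \cite{DKS}. We compare $L$-values in section~\ref{compare}, and the last two sections contain the proofs of Theorems 1--3.

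\section{First observations}

\begin{lemma}\label{cyclic}
Let $\Gamma$ be a profinite group and let $C_1,\ldots,C_a$ and $C'_1,\ldots,C'_b$ be procyclic closed subgroups. Assume that
\[
\sum_i \#(\Gamma/U)^{C_i}=\sum_j \#(\Gamma/U)^{C'_j}
\]
for every open subgroup $U$. Then $a=b$ and, after renumbering, $C_i$ is conjugate to $C_i'$ for all $i$.
\end{lemma}

\begin{proof}
Taking $U=\Gamma$ gives $a=b$. Let $\Gamma$ be finite and let $C$ be a cyclic subgroup. By Artin's induction theorem, the characteristic function of the set of generators of conjugates of $C$ is a rational combination of permutation characters. Hence the class of $C$ occurs equally often in both lists. In general, one of the finitely many renumberings works for a cofinal set of finite quotients, and we conclude by compactness.
\end{proof}

\begin{proposition}\label{isreal}
Let $k$ be totally real and let $k'$ be any number field. If $\Spec(\O_k)_\et$ and $\Spec(\O_{k'})_\et$ are weakly equivalent, then $k'$ is totally real and the induced isomorphism $\sigma\colon G\to G'$ is real.
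\end{proposition}

\begin{proof}
Corresponding finite \'etale coverings have isomorphic cohomology with finite coefficients (\cite{AM}, (4.3)). For a number field $E$ with $r_1(E)$ real and $r_2(E)$ complex places we have
\[
\dim H^4_\et(\Spec(\O_E),\Z/2\Z)=r_1(E)
\]
by \cite{Mi}, II,\,\S\S2--3, and the Euler characteristic of $\Spec(\O_E)$ with coefficients in $\Z/3\Z$ is $r_1(E)+r_2(E)$ by \cite{S1}, Proposition~3.2. Hence $k'$ is totally real, and $r_1(E)=r_1(E')$ for all finite extensions $E$ of $k$ in $k^\nr$. Choose a complex conjugation $c_v\in G$ for each real place $v$ of $k$. If $U=\Gal(k^\nr|E)$, then $r_1(E)=\sum_v\#(G/U)^{c_v}$. Now apply Lemma~\ref{cyclic}.
\end{proof}

\section{\boldmath Construction of the field $k_0$}\label{choice}

We put $t=600$ and fix a set $S$ of $2t$ prime numbers congruent to $1$ modulo~$4$. Let $R$ be their product. The next lemma is a variant of an averaging argument of Prachar \cite{Pr}.

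\begin{lemma}
There are arbitrarily large odd integers $m$ for which there exist $t$ prime numbers $q\equiv1\bmod m$ with $q\leq m(\log m)^3$.
\end{lemma}

\begin{proof}
Let $M$ be large and let $a\leq(\log M)^2$ be even and positive. The Siegel--Walfisz theorem for the progression $a+1\bmod 2a$ shows that $am+1$ is prime for at least $M/(2\log M)$ odd integers $m\in(M,2M]$. Summing over $a$, we find one $m$ which occurs for at least $\frac15\log M$ values of $a$.
\end{proof}

We fix such an $m$, so large that
\begin{equation}\label{mlarge}
16R^2(\log m)^{3t}\leq m.
\end{equation}
Let $T$ be a set of $t$ primes as in the lemma and let $Q$ be their product. Then $T$ is disjoint from $S\cup\{3\}$, and $m^t\leq Q\leq m^t(\log m)^{3t}$.

\begin{definition}
For a power $r$ of $2$, let $\cF_r$ be the set of totally real Galois extensions $F|\Q$ of degree $r$ which are unramified outside $S$, have ramification indices at most $2$, and in which the primes of $T$ split completely.
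\end{definition}

The discriminant of $F\in\cF_r$ satisfies $d_F\leq R^{r/2}$. It is essential that this bound does not depend on $m$. The following lemma uses the technique of cutting a tower by Frobenius elements, cf.\ \cite{HMR}.

\begin{lemma}\label{cut}
{\rm (i)} Every $g\in\Gal(\overline\Q|\Q)$ acts trivially on some $F\in\cF_r$.

\noindent
{\rm (ii)} If $r=2^\nu$, then $\#\cF_r\leq 2^{\nu^3+2t\nu}$.
\end{lemma}

\begin{proof}
The Galois group $P$ of the maximal totally real $2$-extension of $\Q$ unramified outside $S$ has generator rank $2t$ and relation rank at most $2t+1$ (\cite{NSW}, X,\,\S7). Add the following relations: the square of an inertia generator for each prime in $S$, a Frobenius element for each prime in $T$, and the image of~$g$. The resulting pro-$2$-group has generator rank $h^1\geq t-1$ and relation rank
\[
h^2\leq h^1+3t+2\leq (h^1)^2/4 .
\]
It is infinite by the theorem of Golod and \v Safarevi\v c, so it has a quotient of order~$r$. This shows (i). There are at most $2^{\nu^3}$ groups of order $2^\nu$, and $P$ has at most $2^{2t\nu}$ homomorphisms to each of them. This shows (ii).
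\end{proof}

For $F\in\cF_r$ let $\Cl^Q(F)$ be the ray class group modulo $Q\O_F$, without sign conditions. We put
\[
A_F=\Cl^Q(F)/m,
\]
written additively, and denote the associated class field by $F^\sharp$. It is totally real, Galois over $\Q$, tamely ramified and unramified outside $S\cup T$, and its ramification indices over $\Q$ divide $2m$.

\begin{definition}
We let $k_0$ be a totally real field of degree $2m$ which is totally ramified at the primes in $S\cup T\cup\{3\}$.
\end{definition}

Such a field exists by weak approximation: take a monic polynomial with real roots which is Eisenstein at these primes. Abhyankar's lemma yields the

\begin{lemma}\label{abh}
If $k\supset k_0$ is totally real, then $\sqrt{-3}\in k^\nr$, and $F^\sharp\subset k^+$ for all $r$ and all $F\in\cF_r$.
\end{lemma}

\section{Separating the primes}\label{sepsect}

\begin{quote}
{\it From now on $r$ is a large power of $2$, and $x=m^{20r}$.}
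\end{quote}

\noindent
Thus $r$ is proportional to $\log x$, we have $Q^r\geq x^{30}$, and $\#\cF_r=x^{o(1)}$. The group $A_F$ is almost as large as $(\O_F/Q)^\times$. This forces most ideals of small norm to have different classes.

\begin{proposition}\label{count}
Let $F\in\cF_r$. All ideals below are prime to $Q$.
\begin{itemize}
\item[\rm (i)] $\#A_F\geq x^{29}$.
\item[\rm (ii)] At most $x^{1/10}$ fractional ideals of the form $\fa\fb^{-1}$, with $\fa$ and $\fb$ integral of norm $\leq x^{10}$, have trivial class in $A_F$.
\item[\rm (iii)] Each class in $A_F$ contains at most $x^{1/10}\max(1,y/x^{20})$ integral ideals of norm $\leq y$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $T$ splits completely in $F$, we have $(\O_F/Q)^\times/m\cong(\Z/m\Z)^{tr}$. The group $\O_F^\times$ is generated by $r$ elements. Hence the image $B$ of $(\O_F/Q)^\times$ in $\Cl^Q(F)$ satisfies $\#(B/m)\geq m^{(t-1)r}$. Kernel and cokernel of $m$ on a finite abelian group have the same order, so
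\[
\#A_F\geq m^{(t-1)r}\geq x^{29}.
\]
This shows (i).

The number of all integral ideals of norm $\leq\sqrt{d_F}$ is at most $d_F\,\zeta_F(2)\leq(2R)^r$. The same bound holds for the class number. Therefore the kernel $W$ of $(\O_F/Q)^\times\to A_F$ satisfies
\[
\#W\leq Q^r(2R)^r/\#A_F\leq\big(2Rm(\log m)^{3t}\big)^r.
\]
Fix a class in $A_F$. For each fractional ideal $\fr$ in this class, Minkowski's theorem allows us to choose a nonzero $\alpha_\fr\in\fr$ with
\[
|\alpha_\fr|_v\leq \big(N(\fr)\sqrt{d_F}\big)^{1/r}\quad\text{for all real places } v .
\]
The ideal $\fc_\fr=\alpha_\fr\fr^{-1}$ is integral of norm $\leq\sqrt{d_F}$; it need not be prime to $Q$. If $\fc_{\fr_1}=\fc_{\fr_2}$, then $\alpha_{\fr_1}/\alpha_{\fr_2}$ generates $\fr_1\fr_2^{-1}$. So this element is prime to $Q$ and its residue lies in~$W$. Call $\fr_1$ and $\fr_2$ equivalent if $\fc_{\fr_1}=\fc_{\fr_2}$ and this residue is~$1$. By (\ref{mlarge}), the number of equivalence classes is at most
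\[
(2R)^r\,\#W\leq (m^2/4)^r=4^{-r}x^{1/10}.
\]

Let $\fr_i=\fa_i\fb_i^{-1}$, $i=1,2$, be equivalent ideals as in (ii), and put $\beta=\alpha_{\fr_1}-\alpha_{\fr_2}$. Then $\beta\in Q(\fb_1\fb_2)^{-1}$. If $\beta$ were nonzero, we would obtain
\[
x^{30}\leq Q^r\leq |N(\beta)|\,N(\fb_1\fb_2)\leq 2^r\sqrt{d_F}\;x^{20},
\]
which is false. Hence $\beta=0$ and $\fr_1=\fr_2$. This shows (ii).

If $\fr_1\neq\fr_2$ are equivalent and integral, then $\alpha_{\fr_1}-\alpha_{\fr_2}$ is a nonzero element of $Q\O_F$. It has absolute value $\geq Q$ at some real place. For $N(\fr)\leq y$ the elements $\alpha_\fr$ lie in a cube of side length $2(y\sqrt{d_F})^{1/r}$. So an equivalence class contains at most
\[
\big(1+2(y\sqrt{d_F})^{1/r}/Q\big)^r\leq 3^r\max(1,y/x^{20})
\]
integral ideals of norm $\leq y$. This shows (iii).
\end{proof}

\begin{definition}
A prime $\p\nmid Q$ of $F$ is {\bf irregular} if it occurs in one of those fractional ideals counted in Proposition~\ref{count}\,{\rm(ii)} which have at most two distinct prime factors. Otherwise it is {\bf regular}.
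\end{definition}

\begin{corollary}\label{regular}
Let $F\in\cF_r$.
\begin{itemize}
\item[\rm (i)] There are at most $2x^{1/10}$ irregular primes.
\item[\rm (ii)] Let $\p^i$ and $\q^j$, $i,j\geq1$, be prime to $Q$ and of norm $\leq x^5$, and assume $[\p^i]=\pm[\q^j]$ in $A_F$. If $\p$ is regular, then $\p^i=\q^j$.
\item[\rm (iii)] For $y\geq x^5$, the sum of $1/N(\fa)$ over the integral ideals $\fa$ with $x^5<N(\fa)\leq y$ in a given class of $A_F$ is at most $x^{1/10-5}(2+\log y)$.
\end{itemize}
\end{corollary}

\begin{proof}
Assertion (i) is clear. In (ii), the ideal $\p^i\q^{\mp j}$ is among those counted in Proposition~\ref{count}\,(ii), so $\p$ cannot occur in it. Assertion (iii) follows from Proposition~\ref{count}\,(iii) by partial summation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{separate}]
Let $\Omega$ be the compositum of all fields $F^\sharp$. Given a large $y$, choose $r$ with $y\leq x^5\leq y^2$. Let $\ell\leq y$ be a prime number outside $S\cup T$ whose Frobenius class is trivial, or equal to that of another prime number $\ell'\leq y$ outside $S\cup T$. By Lemma~\ref{cut}, $\ell$ splits completely in some $F\in\cF_r$. Let $\p\mid\ell$ be a prime of $F$. In the first case $[\p]=0$ in $A_F$. In the second case $\ell'$ also splits completely in $F$, and $[\p]=[\p']$ for some $\p'\mid\ell'$. In both cases $\p$ is irregular. The number of such $\ell$ is therefore at most $2x^{1/10}\,\#\cF_r\leq y^{1/25+o(1)}$.

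Every prime of $T$ ramifies in $\Omega$, since $\Omega$ contains the subfield of degree $m$ of $\Q(\mu_q)$ for $q\in T$. If a prime $\ell'\in S$ happens to be unramified in $\Omega$, the argument above applies to it as well.
\end{proof}

\section{Review of Stickelberger elements}\label{review}

Let $E$ be a totally real field of degree $n$. Let $H$ be a CM field which is abelian over $E$ and unramified at all nonarchimedean primes, and let $H^+$ be its maximal real subfield. We assume that
\[
\Delta=\Gal(H|E)=\langle c\rangle\times A,
\]
where $c$ is the complex conjugation and $A$ has odd order. Let $\eps$ be the quadratic character of $\Delta$. By the theorem of Siegel and Klingen, there is a $\theta\in\Q[A]^\times$ with
\[
\chi(\theta)=L(0,\eps\chi^{-1})\quad\text{for all characters }\chi\text{ of }A.
\]
Let $\mu(H)$ be the group of roots of unity in $H$. Fix a prime $\fv$ of $E$ not dividing $\#\mu(H)$, and let $\Cl^\fv(H)$ be the ray class group modulo $\fv\O_H$. We write $\delta_\fv$ for the image of $1-N(\fv)\Frob_\fv^{-1}$ in $\Z[\Delta]/(1+c)=\Z[A]$. Pontryagin duals carry the action $(gf)(z)=f(gz)$. For odd $p$ we denote by $M_p^-$ the $p$-primary minus part of a finite $\Delta$-module $M$.

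\begin{theorem}\label{dk}{\rm(\cite{DK}, Theorem 1.4)}
For every odd prime number $p$, the Fitting ideal of the $\Z_p[A]$-module $(\Cl^\fv(H)^-_p)^\vee$ is generated by $\delta_\fv\theta$.
\end{theorem}

This is the unramified case of the theorem quoted. In \cite{DK} the contragredient action is used, which changes the statement by the involution $g\mapsto g^{-1}$.

\smallskip
For the prime $2$, fix an embedding $\overline\Q\to\overline\Q_2$ and let $v$ be the valuation with $v(2)=1$. For a character $\chi$ of $A$ put $M^\chi=M\otimes_{\Z[A]}\Z_2[\chi]$. This is an exact functor, as $\#A$ is odd.

\begin{theorem}\label{dks}{\rm(\cite{DKS}, building on \cite{DKSW})}
For $\chi\neq1$ we have
\[
v\big(2^{-n}\chi(\theta)\big)=\length \Cl(H)^\chi-\length \Cl(H^+)^\chi ,
\]
where lengths are taken over $\Z_2[\chi]$.
\end{theorem}

This is the $2$-part of the strong Stark conjecture for $\eps\chi$. Let us indicate how it is read off from the minus part of the equivariant Tamagawa number conjecture, which is proved over $\Z$ in \cite{DKS}. That result says that $\delta_\fv\theta$ generates the inverse determinant of $C_H\otimes^{\mathbf L}_{\Z[\Delta]}\Z[\Delta]/(1+c)$. Here $C_H$ is a perfect complex with two cohomology groups: the units of $H$ congruent to $1$ modulo $\fv$, and an extension of the group $X_H$ of archimedean divisors of degree zero by $\Cl^\fv(H)$. The tensor product is the cone of $C_{H^+}\to C_H$, so $v(\chi(\delta_\fv\theta))$ is the alternating sum of the lengths of the $\chi$-components of its cohomology. The class groups contribute the right hand side of the formula, and the residue fields at $\fv$ contribute $v(\chi(\delta_\fv))$. The cokernel $X_H/2$ of $X_{H^+}\to X_H$ contributes~$n$. The group $\O_H^\times/\O_{H^+}^\times$ contributes nothing, since it embeds into $\mu(H)$, and $A$ acts trivially on the $2$-part of $\mu(H)$.

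\smallskip
We also need two facts from commutative algebra.

\begin{lemma}\label{cg}{\rm(\cite{CG}, Propositions 4 and 6)}
A finite $\Z_p[A]$-module with principal Fitting ideal has projective dimension $\leq1$. If
\[
0\to M_1\to P_1\to P_2\to M_2\to0
\]
is an exact sequence of finite $\Z_p[A]$-modules and $P_1$, $P_2$ have projective dimension $\leq1$, then $\Fitt(M_1^\vee)\,\Fitt(P_2)=\Fitt(M_2)\,\Fitt(P_1)$.
\end{lemma}

\begin{corollary}\label{fitt}
For odd $p$ we have $\Fitt(\Cl(H)^-_p)=\theta\cdot\Ann(\mu(H)_p^-)$ in $\Z_p[A]$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{cg} to the dual of the exact sequence
\[
0\to\mu(H)^-_p\to\big((\O_H/\fv)^\times\big)^-_p\to\Cl^\fv(H)^-_p\to\Cl(H)^-_p\to0 .
\]
The dual of the second term is isomorphic to $\Z_p[A]/(\delta_\fv)$, and the dual of the third term has Fitting ideal $(\delta_\fv\theta)$ by Theorem~\ref{dk}. The group $\mu(H)$ is cyclic, and the non-zero-divisor $\delta_\fv$ cancels.
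\end{proof}

\section{\boldmath Comparison of $L$-values}\label{compare}

Let $k$, $k'$ and $\sigma$ be as in Theorem~\ref{main}, and fix a constant $C$. In this section and in Proposition~\ref{match} we make the following assumption.

\begin{quote}
{\it $E$ is an extension of $k$ in $k^+$ with $[E:k]\leq Cr^3$. There are fields $F,F_1\in\cF_r$ with $F\subset E$ and $F_1\subset E'$.}
\end{quote}

\noindent
Implied constants may depend on $k$, $k'$, $C$ and on the data fixed in section~\ref{choice}, but not on $r$ or $E$. We put $n=[E:\Q]$ and $n'=[E':\Q]$. Since $E|k$ and $E'|k'$ are unramified, the numbers $n$, $n'$, $\log d_E$ and $\log d_{E'}$ are $O((\log x)^3)$.

Put $A=\Cl(E)/m$. As $m$ is odd, $A$ is the largest abelian quotient of $\Gal(k^\nr|E)$ of exponent dividing $m$, and we identify it with $\Cl(E')/m$ by means of $\sigma$. By Lemma~\ref{abh}, the norm of ideals prime to $Q$ induces homomorphisms
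\[
A\longrightarrow A_F,\qquad A\longrightarrow A_{F_1}.
\]
The image of the first has index at most $n$. Hence $\#A\geq x^{28}$ for large $r$.

Let $H^+|E$ be the class field of $A$ and put $H=H^+(\sqrt{-3})\subset k^\nr$. Since $\sigma$ is real, $H'$ is a CM field with maximal real subfield $(H^+)'$. Thus section~\ref{review} applies to $H|E$ and to $H'|E'$. We mark the objects belonging to $H'|E'$ with a dash, and define
\[
\rho(\chi)=\frac{2^{-n}\chi(\theta)}{2^{-n'}\chi(\theta')}\in\Q(\mu_m)^\times
\]
for the characters $\chi$ of $A$. Let $A_0\subset A$ be the subgroup acting trivially on $\mu(H)$ and on $\mu(H')$, and let $\Xi$ be the group of characters of $A/A_0$. The fields $k^\nr$ and $k'^{\,\nr}$ contain only finitely many roots of unity, so $\#\Xi=O(1)$.

\begin{proposition}\label{units}
{\rm (i)} For each odd prime number $p$ there is a $u_p\in\Z_p[A]^\times$ such that $\chi(u_p)=\rho(\chi)$ in $\Q_p\otimes\Q(\mu_m)$ for all $\chi\notin\Xi$.

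\noindent
{\rm (ii)} For $\chi\notin\Xi$ we have $\rho(\chi)\in\Z[\mu_m]^\times$.
\end{proposition}

\begin{proof}
The group $\Cl(H)$ is the abelianization of $\Gal(k^\nr|H)$, and $\Cl(H^+)$ is the abelianization of $\Gal(k^+|H^+)$. So $\sigma$ induces equivariant isomorphisms of these groups with their dashed counterparts.

Put $u=2^{n'-n}\theta/\theta'$ and let $p$ be odd. Corollary~\ref{fitt} shows that
\[
u\cdot\Ann(\mu(H)^-_p)=\Ann(\mu(H')^-_p).
\]
In particular, $(g-1)u\in\Z_p[A]$ for all $g\in A_0$. This means that the coefficients of $u$ are constant modulo $\Z_p$ on the cosets of $A_0$. Hence the image of $u$ in $\Q_p[A]/(\sum_{g\in A_0}g)$ lies in the image of $\Z_p[A]$. The same is true for $u^{-1}$. Since $\Z_p[A]$ is semilocal, a unit of a quotient ring lifts to a unit $u_p$. The characters $\chi\notin\Xi$ vanish on $\sum_{g\in A_0}g$, and (i) follows.

By (i), $\rho(\chi)$ is a unit at all primes not dividing $2$. By Theorem~\ref{dks}, applied to every embedding $\overline\Q\to\overline\Q_2$, it is a unit at the primes dividing $2$.
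\end{proof}

We put $B=(\log x)^4$ and $Y=\exp((\log x)^{10})$. In the following sums, $\fP^j$ runs through the prime powers of $E$ with $j\geq1$. Let
\[
\lambda(\chi)=\mathrm{Re}\sum_{N(\fP^j)\leq Y}\frac{\eps\chi(\fP^j)}{j\,N(\fP^j)} .
\]
We have $\lambda(\chi)=O(n\log\log Y)=O(B)$ for every $\chi$.

\begin{lemma}\label{analytic}
There is a real number $\kappa=O(B)$ such that, for all $\chi\neq1$,
\[
\log|\rho(\chi)|=\kappa+\lambda(\chi)-\lambda'(\chi)+O(x^{-10}).
\]
\end{lemma}

\begin{proof}
The character $\eps\chi$ is totally odd and unramified at all nonarchimedean primes. The functional equation therefore gives
\[
|L(0,\eps\chi^{-1})|=\pi^{-n}\sqrt{d_E}\;|L(1,\eps\chi)| ,
\]
and similarly over $E'$. It remains to show that $\log|L(1,\eps\chi)|=\lambda(\chi)+O(x^{-10})$.

Let $M|E$ be the cyclic extension defined by $\eps\chi$, of degree $\leq2m$, and put $n_M=[M:\Q]$. We use the effective \v Cebotarev theorem \cite{LO}, Theorem~9.2. For $g\in\Gal(M|E)$ and $\log y\geq 10\,n_M(\log d_M)^2$ it states that
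\[
\sum_{\substack{N(\fP^j)\leq y\\ \Frob_\fP^j=g}}\log N(\fP)=\frac{y-\chi_0(g)\,y^{\beta}/\beta}{[M:E]}+O\Big(y\exp\big(-c_1\sqrt{(\log y)/n_M}\,\big)\Big).
\]
Here $c_1>0$ is absolute, and the term with the real character $\chi_0$ is present only if $\zeta_M$ has an exceptional zero $\beta$. Since $n_M(\log d_M)^2=O((\log x)^9)$, the formula holds for $y\geq Y$. Multiply it by $\eps\chi(g)$ and sum over $g$. The character $\eps\chi$ is not real, so only the error term survives. By partial summation, the terms of norm $>Y$ contribute $O(\exp(-(\log x)^3))$ to the series for $\log L(1,\eps\chi)$. The same argument applies over~$E'$.
\end{proof}

\begin{definition}
The {\bf weight} of a nonzero class $a\in A$ is
\[
w(a)=\sum_{\substack{N(\fP^j)\leq Y\\ [\fP^j]=\pm a}}\frac{\eps(\fP^j)}{j\,N(\fP^j)} .
\]
We define $w'(a)$ in the same way, using $\eps'$ and the primes of $E'$.
\end{definition}

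The next proposition removes the ambiguity by units. The use of the $p$-adic logarithm on a group ring is familiar from the theory of Whitehead groups, cf.~\cite{Ol}.

\begin{proposition}\label{weights}
For all but $O(B^2)$ classes $a\in A$ we have
\[
w(a)=w'(a)+O(x^{-10}).
\]
\end{proposition}

\begin{proof}
Let $U$ be the lattice $\Z[\mu_m]^\times/\text{torsion}$, written additively, and fix a hermitian norm on $U\otimes\C$. Let $\Phi(\chi)\in U$ be the class of $\rho(\chi)$ for $\chi\notin\Xi$, and put $\Phi(\chi)=0$ for $\chi\in\Xi$. The conjugates of $\rho(\chi)$ are the numbers $\rho(\chi^s)$, $s\in(\Z/m\Z)^\times$. So Lemma~\ref{analytic} implies $\|\Phi(\chi)\|=O(B)$. By Parseval's identity, the Fourier transform
\[
\widehat\Phi(a)=\frac1{\#A}\sum_\chi\chi(a)^{-1}\,\Phi(\chi)\in U\otimes\C
\]
satisfies
\begin{equation}\label{parseval}
\sum_{a\in A}\|\widehat\Phi(a)\|^2=O(B^2).
\end{equation}

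For $a,b\in A$ with $a-b\in A_0$ and for $\xi\in\mu_m$ we consider
\[
\Psi=\sum_{s\in(\Z/m\Z)^\times}\xi^s\big(\widehat\Phi(sa)-\widehat\Phi(sb)\big)=\frac1{\#A}\sum_\chi e_\chi\,\Phi(\chi),
\]
where $e_\chi=\sum_s\xi^s\big(\chi(a)^{-s}-\chi(b)^{-s}\big)$. The $e_\chi$ are rational integers, and $e_\chi=0$ for $\chi\in\Xi$. In particular, $\Psi\in U\otimes\Z[1/m]$.

\smallskip
We claim that $\Psi\in D^{-1}U$ for a positive integer $D$ which depends only on~$m$. Let $p$ divide $m$. Since $mA=0$, there is an integer $f\geq1$, depending only on $m$, such that $u^f\equiv1\bmod p$ for all $u\in\Z_p[A]^\times$. Hence the coefficients $\gamma_g$, $g\in A$, of $\log u_p=f^{-1}\log(u_p^f)$ lie in $f^{-1}\Z_p$. Let
\[
\log_p\colon U\otimes\Q_p\longrightarrow\Q_p\otimes\Q(\mu_m)
\]
be the linear map given by the $p$-adic logarithm. By Proposition~\ref{units}, we have $\log_p\Phi(\chi)=\chi(\log u_p)$ whenever $e_\chi\neq0$. Therefore
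\[
\log_p\Psi=\frac1{\#A}\sum_\chi e_\chi\,\chi(\log u_p)=\sum_s\xi^s(\gamma_{sa}-\gamma_{sb})\ \in\ f^{-1}\Z_p\otimes\Z[\mu_m].
\]
The map $\log_p$ is injective, because Leopoldt's conjecture holds for $\Q(\mu_m)$ by Brumer's theorem \cite{Br}. So the $p$-part of the denominator of $\Psi$ is bounded in terms of $m$. This proves the claim.

\smallskip
Choose $\eta>0$ such that every nonzero element of $D^{-1}U$ has norm greater than $2m\eta$. Call $a$ small if $\|\widehat\Phi(sa)\|\leq\eta$ for all $s\in(\Z/m\Z)^\times$. By (\ref{parseval}), all but $O(B^2)$ classes are small. If $a$ and $b$ are small and $a-b\in A_0$, then $\Psi=0$ for every $\xi$, and Fourier inversion on $\Z/m\Z$ gives $\widehat\Phi(a)=\widehat\Phi(b)$. For large $r$, at least half of each coset of $A_0$ is small. Using (\ref{parseval}) again, we obtain
\[
\|\widehat\Phi(a)\|=O\big(B\,(\#A)^{-1/2}\big)=O(x^{-13})\quad\text{for all small }a .
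\]

Finally, apply to $\widehat\Phi(a)$ the linear form on $U\otimes\C$ given by $u\mapsto\log|u|$, and insert Lemma~\ref{analytic}. Including the $O(1)$ characters in $\Xi$ changes the result by $O(B/\#A)$. For small $a$ we find
\[
\frac1{\#A}\sum_\chi\chi(a)^{-1}\big(\kappa+\lambda(\chi)-\lambda'(\chi)\big)=O(x^{-10}).
\]
If $a\neq0$, then $a\neq-a$, and the left hand side equals $\frac12(w(a)-w'(a))$.
\end{proof}

\section{Proof of Theorem 1}

For a number field $M$ and a prime number $\ell$, let $n_M(\ell)$ be the number of primes of $M$ of norm $\ell$.

\begin{proposition}\label{match}
Let $E$ be as in section~\ref{compare}. Then $n_E(\ell)=n_{E'}(\ell)$ for all but $O(x^{4/5})$ prime numbers $\ell\in(x,2x]$.
\end{proposition}

\begin{proof}
Call $a\in A$ bad for $E$ if $a=0$, or if $\pm a$ contains a prime power $\fP^j$ of $E$ of one of the following types:

\smallskip
\begin{compactitem}
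\item[(a)] $\fP$ divides $Q$,
\item[(b)] $N(\fP^j)\leq x^5$ and $\fP$ lies above an irregular prime of $F$,
\item[(c)] $N(\fP^j)\leq x^{6/5}$ and $N(\fP^j)$ is not a prime number.
\end{compactitem}

\smallskip\noindent
Type (a) accounts for $O(n)$ classes, since $mA=0$. Type (b) accounts for $O(nx^{1/10}\log x)$ classes by Corollary~\ref{regular}\,(i), and type (c) for $O(nx^{3/5}\log x)$ classes. Define the classes bad for $E'$ in the same way, with $F_1$ in place of $F$. Call $a$ good if it is bad for neither field and satisfies the estimate of Proposition~\ref{weights}. All but $O(x^{2/3})$ classes are good.

Let $a$ be good. The norms to $F$ of the prime powers in $\pm a$ lie in a pair of opposite classes of $A_F$, and each ideal of $F$ is the norm of at most $n$ prime powers of $E$. By Corollary~\ref{regular}\,(iii), the terms of norm $>x^5$ contribute $O(x^{-4})$ to $w(a)$. By Corollary~\ref{regular}\,(ii), all terms of norm $\leq x^5$ have the same norm to $F$. Hence there are at most $n$ of them, and they all have the same absolute norm. The analogous statements hold for $w'(a)$.

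By Proposition~\ref{count}\,(iii), a class of $A$ contains primes of $E$ of at most $x^{1/10}$ different prime norms $\ell\in(x,2x]$. After discarding $O(x^{4/5})$ values of $\ell$, we may therefore assume that all primes of $E$ of norm $\ell$ have good classes. Let $a$ be one of these classes, and let $b$ be the number of primes of $E$ of norm $\ell$ in $\pm a$, so that $1\leq b\leq n$. The character $\eps$ takes the same value $\big(\frac{-3}{\ell}\big)$ on all of them. Hence
\[
w'(a)=w(a)+O(x^{-10})=\pm\frac b\ell+O(x^{-4}).
\]
It follows that $\pm a$ contains prime powers of $E'$ of norm $\leq x^5$, and that their common norm $\ell'$ satisfies $\ell'\leq3n'x\leq x^{6/5}$. Since $a$ is good, $\ell'$ is a prime number. Thus
\[
w'(a)=\frac{b'}{\ell'}+O(x^{-4})
\]
for an integer $b'$ whose absolute value is at most the number of primes of $E'$ of norm $\ell'$ in $\pm a$.

The integer $\pm b\ell'-b'\ell$ is $O(x^{11/5-4})$, hence zero for large $r$. As $0<b<\ell$, we conclude that $\ell'=\ell$ and $|b'|=b$. Summing over the pairs $\pm a$ gives $n_E(\ell)\leq n_{E'}(\ell)$.

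The assumption on $E$ is symmetric in $k$ and $k'$. Applying section~\ref{compare} and the argument above to $\sigma^{-1}$, with $\sqrt{-3}$ now adjoined on the side of $k'$, we obtain the opposite inequality.
\end{proof}

The field $E$ in Proposition~\ref{match} grows with $x$. It remains to descend to a fixed field.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $E_0$ be a finite extension of $k$ in $k^+$. To a triple $F,F_1,F_2\in\cF_r$ we attach the compositum $E$ of $E_0$, of $F$, and of the subfield of $k^+$ which corresponds to $k'F_1F_2$ under $\sigma$. Then $E$ satisfies the assumption of section~\ref{compare} with $C=[E_0:k]$. There are $x^{o(1)}$ triples. By Proposition~\ref{match}, all but $o(x/\log x)$ prime numbers $\ell\in(x,2x]$ satisfy
\begin{equation}\label{alltriples}
n_E(\ell)=n_{E'}(\ell)\quad\text{for every triple.}
\end{equation}

Fix such an $\ell$. Let $P$ and $P'$ be the sets of primes of norm $\ell$ in $E_0$ and $E_0'$, respectively. We show that $\#P\leq\#P'$, and may assume $P\neq\varnothing$. By Lemma~\ref{cut}, we can choose $F\in\cF_r$ in which $\ell$ splits completely. Put
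\begin{align*}
b&=\#\{\fl'\in P'\mid \sigma^{-1}(\Frob_{\fl'})\text{ acts trivially on }F\},\\
P(F_1)&=\{\fl\in P\mid \sigma(\Frob_\fl)\text{ acts trivially on }F_1\},\qquad F_1\in\cF_r .
\end{align*}
The extensions $E|E_0$ and $E'|E'_0$ are unramified and Galois, of the same degree. So (\ref{alltriples}) says that the number of $\fl\in P$ which split completely in $E$ equals the number of $\fl'\in P'$ which split completely in $E'$. On any field in $\cF_r$, both $\Frob_\fl$ and $\Frob_{\fl'}$ act as a Frobenius element of $\ell$. We obtain, for all $F_1,F_2\in\cF_r$,
\[
\#\big(P(F_1)\cap P(F_2)\big)=
\begin{cases}
b,&\text{if $\ell$ splits completely in $F_1F_2$,}\\
0,&\text{otherwise.}
\end{cases}
\]
The case $F_1=F_2$ shows the following: if $P(F_1)$ is nonempty, then it has $b$ elements and $\ell$ splits completely in $F_1$. The general case then shows that any two nonempty sets $P(F_1)$ and $P(F_2)$ coincide. By Lemma~\ref{cut}, these sets cover~$P$. Hence $\#P=b\leq\#P'$.

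By symmetry, $n_{E_0}(\ell)=n_{E'_0}(\ell)$ for all but $o(x/\log x)$ prime numbers $\ell\in(x,2x]$. For unramified $\ell$ these two numbers are the values at $\Frob_\ell$ of the permutation characters of $\Gal(\overline\Q|\Q)$ attached to $E_0$ and $E_0'$. Letting $r$ tend to infinity, we deduce from \v Cebotarev's density theorem that the two characters are equal. Therefore $\zeta_{E_0}(s)=\zeta_{E'_0}(s)$, and $E_0$ and $E'_0$ have the same degree and the same Galois closure over $\Q$. If $E_0|\Q$ is Galois, this forces $E_0=E'_0$.
\end{proof}

\section{Proof of Theorems 2 and 3}

\begin{proof}[Proof of Theorem~\ref{local}]
We identify $G^+$ with $G'^+$ by means of $\sigma$. Choose a decomposition group $G_\p\subset G^+$ for each prime $\p$ of $k$, and likewise for $k'$. These groups are procyclic. We construct the bijection between the primes of norm $q$ by induction on the prime power $q$.

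Let $U\subset G^+$ be open, with fixed field $E$. The number of primes of $E$ of norm $q$ is
\[
\sum_{N(\p)=q}\#(G^+/U)^{G_\p}\ +\sum_{\substack{f\geq2\\ N(\p)^f=q}}\#\{\text{$G_\p$-orbits of length $f$ in $G^+/U$}\}.
\]
By Theorem~\ref{main}, it equals the corresponding number for $E'$. By the induction hypothesis, the second sum is the same for $k$ and $k'$. Hence so is the first sum, for every $U$, and Lemma~\ref{cyclic} provides the required bijection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{homotopy}]
By Proposition~\ref{isreal}, the field $k'$ is totally real and there is a real isomorphism $G\to G'$. Now Theorem~\ref{main} applies.
\end{proof}

\end{document}
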